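\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Homological epimorphisms which are not localizations]{Homological epimorphisms of finite dimensional algebras which are not localizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

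\begin{abstract}
We show that a homological epimorphism between finite dimensional algebras need not be a universal localization, and need not arise from any set of perfect complexes. Over every field there is an $11$-dimensional algebra of $6\times 6$ matrices whose inclusion in the full matrix algebra is a homological epimorphism annihilating no nonzero perfect complex. Up to Morita equivalence, every nonzero finite dimensional algebra is the target of such a map.

When the source has finite global dimension, the kernel of derived extension of scalars is generated by a perfect complex. We show that the shortest nonzero perfect complex in the kernel can still be arbitrarily long, even for algebras whose quivers have no oriented cycles.
\end{abstract}

\maketitle

\section{Introduction}

A map of rings $f:A\lra B$ is a {\em homological epimorphism} if multiplication $B\Lotimes_AB\lra B$ is a quasi-isomorphism. In that case the derived category $\D(B)$ is the quotient of $\D(A)$ by the {\em kernel}
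\[ \cK(f)=\{X\in \D(A) \mid X\Lotimes_AB=0\}. \]
We ask whether this quotient can be described by finite data when $A$ and $B$ are both finite dimensional over a field. The strong form of the question is whether $f$ must be a universal localization, obtained by inverting maps between finitely generated projective modules. The weak form allows perfect complexes of any length, and asks whether they generate $\cK(f)$.

We answer both forms in the negative. For each nonzero finite dimensional algebra $\Lambda$ we construct a proper subalgebra $A\subset M_d(\Lambda)$ whose inclusion is a homological epimorphism (Theorem \ref{thm:epi}) with no nonzero perfect complex in its kernel (Theorem \ref{thm:main}). For algebras of finite global dimension the weak form does hold, but the strong form fails, and so does every intermediate form with a fixed bound on the length of the complexes (Theorem \ref{thm:length}).

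\subsection{Motivation}
Homological epimorphisms were introduced by Geigle and Lenzing \cite{GL}, and they are a standard source of recollements \cite{AKL, NS}. When $f$ is also a universal localization \cite{Schofield}, the cones of the inverted maps generate $\cK(f)$. This makes $\cK(f)$ the derived category of a small differential graded category, and it gives the localization sequence in algebraic $K$-theory of Neeman and Ranicki \cite{NR}. A universal localization of a finite dimensional algebra need not be homological \cite{NRS}. Our concern is the opposite implication.

There are several positive results. Every homological epimorphism out of a hereditary ring is a universal localization, by Krause and \v{S}\v{t}ov\'{\i}\v{c}ek \cite[6.1]{KS}. Marks and Vit\'oria \cite{MV} reach the same conclusion when $B$ is a finitely presented $A$-module of projective dimension at most one, and Marks and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{MS} reach it for algebras of finite representation type. Theorem \ref{thm:length} shows that the bound in \cite{MV} cannot be raised to two.

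The weak form of the question is the part of the telescope conjecture for $\D(A)$ in which the localization, as well as the ring, is finite dimensional. That conjecture says that smashing subcategories are generated by compact objects; see \cite{Krause}. It holds for commutative Noetherian rings \cite{Neeman} and for hereditary rings \cite{KS}. Keller's counterexample \cite{Keller}, and those of Bazzoni and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{BS}, come from idempotent ideals in non-Noetherian rings. In our examples everything is finite: the kernel is generated by the finite dimensional module $B/A$, and the quotient can be the derived category of the ground field. The obstruction to compact generation is an inequality between dimensions.

\subsection{Organization}
The algebras are defined in Section \ref{sec:algebras}. In Section \ref{sec:epi} we write down a projective resolution and use it to prove that the inclusions are homological epimorphisms. Section \ref{sec:perfect} contains the inequality and its consequences, and Section \ref{sec:finite} treats finite global dimension. Appendix \ref{app:kernel} collects the standard facts about $\cK(f)$ that we use.

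Throughout, $k$ is an arbitrary field and algebras are unital $k$-algebras. Modules are right modules, and matrices act on row vectors from the right.

\section{Algebras of matrices}\label{sec:algebras}

\subsection{The first example}\label{subsec:first}
Let $A\subset M_6(k)$ consist of the matrices
\begin{equation}\label{eq:first}
\begin{pmatrix}
\lambda&a_1&a_2&b_1&b_2&z\\
0&\lambda&0&0&0&x_1\\
0&0&\lambda&0&0&x_2\\
0&0&0&c&0&y_1\\
0&0&0&0&c&y_2\\
0&0&0&0&0&c
\end{pmatrix}.
\end{equation}
This algebra has dimension $11$, it has two simple modules, and the cube of its radical is zero. It is obtained from the incidence algebra of a poset with six elements by identifying vertices, so its inclusion in that incidence algebra is a radical embedding in the sense of \cite{EHIS}.

The module $E=k^6$ has three layers. Its top is one simple module, its socle is the other, and its middle layer contains each of them twice. We will see that $\RHom_A(E,E)=k$, although $E$ has infinite projective dimension. On the other hand, if $X$ is a nonzero perfect complex, the contribution of the middle layer to $\RHom_A(X,E)$ is too large to be cancelled by the other two.

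\subsection{General coefficients}\label{subsec:general}
Now let $\Lambda$ be any nonzero finite dimensional algebra. Put
\[ V=(\Lambda/\rad\Lambda)\oplus(\Lambda/\rad\Lambda), \qquad r=\dim_kV,\qquad d=r+4. \]
Thus $V$ is a semisimple $\Lambda$-module containing every simple module at least twice. A choice of basis of $V$ gives an algebra map $\rho:\Lambda\lra M_r(k)$. We regard $k$ as a central subalgebra of $\Lambda$, and we write $B=M_d(\Lambda)$.

Let $A=A(\Lambda)\subset B$ consist of the block matrices
\begin{equation}\label{eq:general}
\begin{pmatrix}
\lambda&a&b&z\\
0&\rho(\lambda)&0&x\\
0&0&cI_2&y\\
0&0&0&c
\end{pmatrix}
\end{equation}
with diagonal blocks of sizes $1,r,2,1$. The first row has arbitrary entries in $\Lambda$, whereas $c$ and the entries of the columns $x$ and $y$ lie in $k$. Block multiplication shows that $A$ is a subalgebra. For $\Lambda=k$ it is the algebra \eqref{eq:first}.

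The map $A\lra\Lambda\times k$ given by $(\lambda,c)$ is surjective, and its kernel consists of strictly upper triangular matrices. The simple $A$-modules are therefore the simple $\Lambda$-modules, on which $A$ acts through $\lambda$, together with a one dimensional module $S$, on which $A$ acts through $c$.

\subsection{Modules}\label{subsec:modules}
Consider the idempotent
\[ \eps=\mathrm{diag}(0,0,I_2,1)\in A. \]
Let $\xi_1,\ldots,\xi_r$ and $\eta_1,\eta_2$ be the matrix units in the positions of the entries of $x$ and $y$. These lie in the last column, so each spans a right ideal of $A$ isomorphic to $S$. The projective module $\eps A$ has basis $\eps,\eta_1,\eta_2$, which gives an exact sequence
\begin{equation}\label{eq:S}
0\lra k\eta_1\oplus k\eta_2\lra \eps A\lra S\lra 0 .
\end{equation}

For a $\Lambda$-module $M$, the row vectors $M^d$ form a $B$-module, and every $B$-module is of this form. We write elements of $M^d$ as
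\[ (t,v,w,s)\in M\oplus M^r\oplus M^2\oplus M. \]
Let $E=\Lambda^d$, so that $B\cong E^d$ as a $B$-module. Taking the first row of a matrix defines a surjection $(1-\eps)A\lra E$. An element of $(1-\eps)A$ has $c=0$ and $y=0$, and if its first row vanishes then so does $\rho(\lambda)$. We obtain an exact sequence
\begin{equation}\label{eq:E}
0\lra k\xi_1\oplus\cdots\oplus k\xi_r\lra (1-\eps)A\lra E\lra 0 .
\end{equation}

\section{Homological epimorphisms}\label{sec:epi}

In this section we compute $\RHom_A(E,N)$ for every $B$-module $N$. The result is as follows.

\begin{thm}\label{thm:epi}
For every nonzero finite dimensional algebra $\Lambda$, the inclusion $A(\Lambda)\lra M_d(\Lambda)$ is a homological epimorphism.
\end{thm}

We use a form of the criterion of Geigle and Lenzing \cite[4.4]{GL}.

\begin{lemma}\label{lem:test}
Let $f:A\lra B$ be a map of finite dimensional algebras. Suppose that the restriction map $\Hom_B(B,N)\lra\RHom_A(B,N)$ is a quasi-isomorphism for every finite dimensional $B$-module $N$. Then $f$ is a homological epimorphism.

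In particular, this holds if $B$ is a full matrix algebra over $k$ whose simple module $E$ satisfies $\End_A(E)=k$ and $\Ext^i_A(E,E)=0$ for $i>0$.
\end{lemma}

\begin{proof}
For $N=\Hom_k(B,k)$, the restriction map is the $k$-linear dual of the multiplication $B\Lotimes_AB\lra B$. In the special case, both $B$ and $N$ are finite sums of copies of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:epi}]
Splicing \eqref{eq:E} with sums of copies of \eqref{eq:S} gives a projective resolution
\[ \cdots\lra(\eps A)^{4r}\lra(\eps A)^{2r}\lra(\eps A)^r\lra(1-\eps)A \]
of $E$. Its differentials are given by left multiplication by the $\xi_i$ and the $\eta_i$. For $N=M^d$, the complex $\RHom_A(E,N)$ is therefore
\begin{equation}\label{eq:complex}
N(1-\eps)\lra(N\eps)^r\lra(N\eps)^{2r}\lra(N\eps)^{4r}\lra\cdots .
\end{equation}
Here $N(1-\eps)$ consists of the pairs $(t,v)$ and $N\eps$ consists of the pairs $(w,s)$. Let $Z\subset N\eps$ be the subspace defined by $w=0$.

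The first differential is right multiplication by $(\xi_1,\ldots,\xi_r)$, that is,
\[ (t,v)\longmapsto\big((0,v_1),\ldots,(0,v_r)\big). \]
Its kernel is defined by $v=0$, and its image is $Z^r$. Each later differential is a direct sum of copies of right multiplication by $(\eta_1,\eta_2)$,
\[ N\eps\lra(N\eps)^2,\qquad (w,s)\longmapsto\big((0,w_1),(0,w_2)\big). \]
This map has kernel $Z$ and image $Z^2$. Hence \eqref{eq:complex} is exact in all positive degrees.

In degree zero we find that the $A$-linear maps $E\lra N$ are those sending the generator $(1,0,0,0)$ to an element $(t,0,0,0)$. These are exactly the $B$-linear maps. Since $B\cong E^d$, Lemma \ref{lem:test} applies.
\end{proof}

\section{Perfect complexes}\label{sec:perfect}

A perfect complex $X$ over a finite dimensional algebra has a {\em minimal} representative: a bounded complex of finitely generated projective modules in which the image of each differential lies in the radical. We write $\beta(X)$ for the total number of indecomposable summands of its terms. Thus $\beta(X)=0$ only if $X=0$.

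\subsection{The inequality}
We keep the notation of Section \ref{subsec:general}.

\begin{prop}\label{prop:inequality}
Let $\Delta$ be a division $k$-algebra, and let $M$ be a $\Delta$-$\Lambda$-bimodule, central over $k$, of finite dimension $m$ over $\Delta$. Then every perfect complex $X$ over $A=A(\Lambda)$ satisfies
\[ \sum_i\dim_\Delta H^i\RHom_A(X,M^d)\ \geq\ m\,\beta(X). \]
\end{prop}

\begin{proof}
Take $X$ to be minimal. For a $\Delta$-$A$-bimodule $L$ of finite dimension over $\Delta$, let $h(L)$ be the total $\Delta$-dimension of the cohomology of the complex $\Hom_A(X,L)$. This number is finite. In a short exact sequence of such bimodules, the value of $h$ on any one term is at most the sum of its values on the other two.

Filter $N=M^d$ by the sub-bimodules $N_1\subset N_2\subset N$, where $N_2$ is defined by $t=0$ and $N_1$ by $t=v=w=0$. From \eqref{eq:general} we read off
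\[ N/N_2\cong M,\qquad N_2/N_1\cong M\otimes_k(V\oplus S^2),\qquad N_1\cong M\otimes_kS. \]
On $N/N_2$ the algebra $A$ acts through $\lambda$. On the other two it acts only on the second tensor factor, because $\rho(\lambda)$ and $c$ have entries in $k$. Two applications of the inequality for short exact sequences give
\begin{equation}\label{eq:three}
h(N)\ \geq\ h(N_2/N_1)-h(N/N_2)-h(N_1).
\end{equation}

Write $\beta(X)=p+q$, where $q$ counts the summands isomorphic to $\eps A$ and $p$ counts the projective covers of simple $\Lambda$-modules. If $\rad A$ annihilates $L$, then $\Hom_A(X,L)$ has zero differential. Since $V$ is semisimple and contains each simple $\Lambda$-module at least twice, this gives
\[ h(N_2/N_1)\geq 2mp+2mq,\qquad h(N_1)=mq. \]
Finally $\Hom_A(\eps A,M)=0$, and for any idempotent $e$ the space $\Hom_A(eA,M)=Me$ has dimension at most $m$. Thus $h(N/N_2)\leq mp$. Substituting in \eqref{eq:three} gives $h(N)\geq m(p+q)$.
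\end{proof}

\subsection{The kernel}
The inequality holds for all $M$, so it persists when we localize $\Lambda$ further. The main case of the next theorem is $\Lambda'=\Lambda$.

\begin{thm}\label{thm:main}
Let $\Lambda$ be a nonzero finite dimensional algebra, and let $\Lambda\lra\Lambda'$ be a homological epimorphism of algebras. Assume that $\Lambda'$ has an algebra map to a simple Artinian algebra; for example, $\Lambda'$ may be any nonzero finite dimensional algebra. Let $f$ be the composite
\[ A(\Lambda)\lra M_d(\Lambda)\lra M_d(\Lambda'). \]
\begin{enumerate}
\item The map $f$ is a homological epimorphism, and $\cK(f)\neq0$.
\item The kernel $\cK(f)$ contains no nonzero perfect complex.
\item A map between finitely generated projective $A(\Lambda)$-modules which becomes invertible over $M_d(\Lambda')$ is already invertible. In particular $f$ is not a universal localization.
\end{enumerate}
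\end{thm}

\begin{proof}
Write $A=A(\Lambda)$ and $B'=M_d(\Lambda')$. By Theorem \ref{thm:epi} and Proposition \ref{prop:GL}, $f$ is a homological epimorphism. Every matrix in its image has zero in the lower left corner, so $f$ is not surjective. Hence $\cK(f)\neq0$ by Proposition \ref{prop:kernel}(1).

Choose a map from $\Lambda'$ to a simple Artinian algebra. Let $M$ be the simple module of that algebra and $\Delta$ its endomorphism ring. Then $0<\dim_\Delta M<\infty$, and $M^d$ is a $B'$-module. If $X\in\cK(f)$ is perfect, then
\[ \RHom_A(X,M^d)\cong\RHom_{B'}(X\Lotimes_AB',M^d)=0 . \]
Proposition \ref{prop:inequality} gives $\beta(X)=0$, which proves (2).

Applying (2) to the cone of a map of projective modules gives the first assertion of (3). If $f$ were a universal localization, it would then be the localization at a set of isomorphisms, and so would be an isomorphism itself.
\end{proof}

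By Proposition \ref{prop:kernel}, the map $f$ gives a recollement of $\D(A)$ with outer terms $\D(B')$ and $\cK(f)$. Theorem \ref{thm:main} shows that the second of these need not be a derived category at all.

\begin{cor}\label{cor:recollement}
For every nonzero finite dimensional algebra $\Lambda$, there is a finite dimensional algebra $A$, with one more simple module than $\Lambda$, and a recollement of $\D(A)$ with the following outer terms. One is $\D(\Lambda)$. The other is a smashing subcategory generated by a single nonzero finite dimensional module, and it is not equivalent to the derived category of any small differential graded category.
\end{cor}

\begin{proof}
Take $\Lambda'=\Lambda$ in Theorem \ref{thm:main}. Since $f$ is injective, $\cK(f)$ is generated by $M_d(\Lambda)/A$, by Proposition \ref{prop:kernel}(1). By Proposition \ref{prop:kernel}(3) it has no nonzero compact objects. The derived category of a small differential graded category is compactly generated.
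\end{proof}

A single algebra can have very many such kernels.

\begin{cor}\label{cor:many}
There is a finite dimensional algebra with three simple modules whose derived category has at least $2^{\max(|k|,\aleph_0)}$ smashing subcategories containing no nonzero perfect complex.
\end{cor}

\begin{proof}
Let $\Lambda$ be the Kronecker algebra, written as
\[ \Lambda=\begin{pmatrix}k&k+ku\\0&k\end{pmatrix}\subset M_2(k[u]). \]
The inclusion is the universal localization at one arrow. It is a homological epimorphism because $\Lambda$ is hereditary \cite[6.1]{KS}. For a set $\Pi$ of monic irreducible polynomials, let $R_\Pi=k[u][\Pi^{-1}]$. Then $\Lambda\lra M_2(R_\Pi)$ is again a homological epimorphism, and its target maps to $M_2(k(u))$. Theorem \ref{thm:main} gives a smashing subcategory $\cK_\Pi$ of $\D(A(\Lambda))$ containing no nonzero perfect complex.

The right orthogonal of $\cK_\Pi$ is $\D(R_\Pi)$, viewed inside the full subcategory $\D(k[u])$ of $\D(A(\Lambda))$. For a monic irreducible polynomial $g$, it contains $k[u]/(g)$ if and only if $g\notin\Pi$. The subcategories $\cK_\Pi$ are therefore distinct.
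\end{proof}

\begin{remark}
Finite generation is essential in Theorem \ref{thm:main}(3). Take the algebra \eqref{eq:first}, and let $\zeta_1,\zeta_2$ be the matrix units in the positions of $b_1,b_2$. Let $I$ be a vector space of countably infinite dimension. Choose isomorphisms $I\oplus I\lra I$ and $I\lra I\oplus I$, with components $\phi_1,\phi_2$ and $\psi_1,\psi_2$ respectively. Left multiplication defines a map
\[ \sum_{i=1}^2(\zeta_i\otimes\phi_i+\xi_i\otimes\psi_i):\ \eps A\otimes_kI\lra(1-\eps)A\otimes_kI. \]
Its image lies in the radical, so it is not invertible. Over $M_6(k)$ it is induced by the direct sum of the two chosen isomorphisms, and so becomes invertible.
\end{remark}

\begin{remark}
For complexes with two terms, obstructions from dimension counts are familiar. If $\Hom_A(\sigma,E)$ is invertible for a map $\sigma$ of finitely generated projective modules, then $E$ is semistable for the weight of $\sigma$ in the sense of King \cite{King}. A module with endomorphism ring $k$ need not be stable for any weight; an example due to Ringel is recorded in \cite{CKW}. Proposition \ref{prop:inequality} treats complexes of all lengths at once, and Theorem \ref{thm:epi} shows that this much instability is compatible with the vanishing of all self-extensions.
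\end{remark}

\section{Finite global dimension}\label{sec:finite}

We say that a nonzero perfect complex has {\em length} $\ell$ if the first and last nonzero terms of its minimal representative are $\ell$ degrees apart. The cone of a non-invertible map between finitely generated projective modules has length at most one.

Let $f:A\lra B$ be a homological epimorphism of finite dimensional algebras, and suppose that $B$ has finite projective dimension $n\geq1$ as an $A$-module. Then the cone of $f$ is a perfect complex of length at most $n$, and it generates $\cK(f)$ by Proposition \ref{prop:kernel}(1). The examples of Section \ref{sec:perfect} thus require infinite global dimension. In this section we show that the bound $n$ cannot be improved.

\begin{thm}\label{thm:length}
For each $n\geq2$ there is a proper subalgebra $A_n\subset M_{6n-4}(k)$ with the following properties.
\begin{enumerate}
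\item The quiver of $A_n$ has no oriented cycles, so $A_n$ has finite global dimension.
\item The inclusion $f_n$ is a homological epimorphism, and $M_{6n-4}(k)$ has projective dimension $n$ as an $A_n$-module.
\item Every nonzero perfect complex in $\cK(f_n)$ has length at least $n$.
\end{enumerate}
In particular $f_n$ is not a universal localization.
\end{thm}

\subsection{The algebras}
We replace each of the two vertices of \eqref{eq:first} by a chain of $n$ vertices. Let $E$ be the vector space with basis
\[ t_j,\ s_j\quad(1\leq j\leq n),\qquad v_{j,i},\ w_{j,i}\quad(1\leq j<n,\ i=1,2). \]
It has dimension $6n-4$. Let $e_j$ be the coordinate projection onto the span of $t_j,v_{j,1},v_{j,2}$, and let $\eps_j$ be the coordinate projection onto the span of $s_j,w_{j,1},w_{j,2}$. For $j=n$ the vectors $v$ and $w$ are omitted.

For basis vectors $x$ and $y$, write $[x,y]$ for the operator taking $x$ to $y$ and the other basis vectors to zero. Operators act on the right, so $[x,y][y,z]=[x,z]$. Let $A_n$ be spanned by the idempotents $e_j,\eps_j$ and the operators
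\begin{equation}\label{eq:operators}
\begin{array}{lll}
{[t_{j+1},v_{j,i}]},\quad & [v_{j,i},s_1], & [t_j,s_1],\\[1mm]
{[t_1,w_{j,i}]}, & [w_{j,i},s_{j+1}],\quad & [t_1,s_j],
\end{array}
\end{equation}
for all indices for which they are defined. The only nonzero products of operators in this list are
\[ [t_{j+1},v_{j,i}][v_{j,i},s_1]=[t_{j+1},s_1],\qquad [t_1,w_{j,i}][w_{j,i},s_{j+1}]=[t_1,s_{j+1}]. \]
Hence $A_n$ is a subalgebra, and \eqref{eq:operators} spans its radical. Each operator in \eqref{eq:operators} goes strictly forward in the ordering
\[ e_n,\ldots,e_1,\eps_1,\ldots,\eps_n \]
of the idempotents. This proves Theorem \ref{thm:length}(1).

\subsection{The resolution}
The calculation of Section \ref{sec:epi} now stops after $n$ steps.

\begin{proof}[Proof of Theorem \ref{thm:length}(2)]
Let $S_j$ be the simple top of $\eps_jA_n$. Then $S_n=\eps_nA_n$. For $j<n$ there is an exact sequence
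\[ 0\lra S_{j+1}^2\lra\eps_jA_n\lra S_j\lra0, \]
whose kernel has basis $[w_{j,1},s_{j+1}],[w_{j,2},s_{j+1}]$.

The map $\bigoplus_je_jA_n\lra E$ taking $e_j$ to $t_j$ is surjective. Its kernel has as a basis the $3(n-1)$ elements
\[ [v_{j,1},s_1],\qquad[v_{j,2},s_1],\qquad[t_{j+1},s_1]-[t_1,s_1]\qquad(1\leq j<n), \]
each of which spans a copy of $S_1$. Splicing these sequences gives a minimal projective resolution of $E$ of length $n$. With $g=3(n-1)$, the complex $\RHom_{A_n}(E,E)$ is
\[ \bigoplus_jEe_j\lra(E\eps_1)^g\lra(E\eps_2)^{2g}\lra\cdots\lra(E\eps_n)^{2^{n-1}g}. \]

The first differential records, as multiples of $s_1$, the coefficients of the $v_{j,i}$ and the differences between the coefficients of $t_{j+1}$ and $t_1$. Its kernel is spanned by $t_1+\cdots+t_n$, and its image is $(ks_1)^g$. The later differentials are sums of copies of the map $E\eps_j\lra(E\eps_{j+1})^2$ which records the coefficients of $w_{j,1}$ and $w_{j,2}$ as multiples of $s_{j+1}$. This map has kernel $ks_j$ and image $(ks_{j+1})^2$. Since $E\eps_n=ks_n$, the complex is exact in every positive degree, including the last. Lemma \ref{lem:test} completes the proof.
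\end{proof}

\subsection{The lower bound}
The count in Proposition \ref{prop:inequality} fails at the two end vertices $e_n$ and $\eps_n$, which have no middle layer. For a short complex we can carry it out in a range of degrees which avoids both.

\begin{proof}[Proof of Theorem \ref{thm:length}(3)]
Suppose that $X\in\cK(f_n)$ is a nonzero minimal perfect complex of length $\ell<n$. After a shift, the complex $C=\Hom_{A_n}(X,E)$ lies in degrees $0,\ldots,\ell$. It is acyclic, and $C^0\neq0$ because none of the idempotents $e_j,\eps_j$ annihilates $E$.

Each $C^m$ is a sum of copies of the spaces $Ee_j$ and $E\eps_j$. Let $T_j^m$, $V_j^m$, $W_j^m$ and $\Sigma_j^m$ be the subspaces of $C^m$ spanned by the copies of $t_j$, of the $v_{j,i}$, of the $w_{j,i}$ and of $s_j$ respectively. Then
\begin{equation}\label{eq:double}
\dim V_j^m=2\dim T_j^m,\qquad\dim W_j^m=2\dim\Sigma_j^m\qquad(j<n).
\end{equation}
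By minimality, the differential $\partial$ of $C$ is given by matrices with entries in the span of \eqref{eq:operators}. Its only possible nonzero components are therefore
\begin{equation}\label{eq:types}
\begin{array}{lll}
T_{j+1}^m\to V_j^{m+1},\quad&V_j^m\to\Sigma_1^{m+1},&T_j^m\to\Sigma_1^{m+1},\\[1mm]
T_1^m\to W_j^{m+1},&W_j^m\to\Sigma_{j+1}^{m+1},\quad&T_1^m\to\Sigma_j^{m+1}.
\end{array}
\end{equation}

Summing over pairs $(j,m)$, set
\[ T'=\bigoplus_{m\leq\ell-j}T_j^m,\qquad
U=\bigoplus_{m\leq\ell-j}V_j^m\ \oplus\ \bigoplus_{m\geq j}W_j^m,\qquad
\Sigma'=\bigoplus_{m\geq j}\Sigma_j^m. \]
Since $0\leq m\leq\ell<n$, the index $j=n$ does not occur in these sums. By \eqref{eq:double},
\[ \dim U=2(\dim T'+\dim\Sigma'). \]
Let $\pi:C\lra U$ be the coordinate projection. From \eqref{eq:types} we see that $\partial U\subset\Sigma'$ and $\pi\partial C=\pi\partial T'$. A cycle in $U$ is a boundary and is fixed by $\pi$, so it lies in $\pi\partial T'$. Thus $\partial|_U$ has image of dimension at most $\dim\Sigma'$ and kernel of dimension at most $\dim T'$. It follows that $\dim U\leq\dim T'+\dim\Sigma'$, and therefore $T'=\Sigma'=0$. In particular,
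\begin{equation}\label{eq:vanishing}
T_j^0=0\quad(j\leq\ell),\qquad\Sigma_1^m=0\quad(m\geq1).
\end{equation}

The spaces $\Sigma_j^0$ consist of cycles in the lowest degree, so they vanish. As $C^0\neq0$, some $T_j^0$ is nonzero, and $j>\ell$ by \eqref{eq:vanishing}. No component in \eqref{eq:types} has a space $T_i^m$ as its target, so acyclicity makes $\partial$ injective on each $T_i^m$. For $i\geq2$ and $m\geq0$, it follows from \eqref{eq:types} and \eqref{eq:vanishing} that $\partial T_i^m\subset V_{i-1}^{m+1}$. By \eqref{eq:double}, $T_i^m\neq0$ then implies $T_{i-1}^{m+1}\neq0$. Starting from $T_j^0$ and applying this $\ell$ times, we obtain $T_{j-\ell}^{\ell}\neq0$. But $\partial$ vanishes on $C^\ell$, which contradicts injectivity.

Since $n\geq2$, the kernel contains no nonzero perfect complex of length at most one. As in Theorem \ref{thm:main}(3), it follows that $f_n$ is not a universal localization.
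\end{proof}

\appendix

\section{The kernel of a homological epimorphism}\label{app:kernel}

The material here is standard; see \cite{GL, Krause, NS}. A localizing subcategory of $\D(A)$ is {\em smashing} if its inclusion has a right adjoint which preserves coproducts. The compact objects of $\D(A)$ are the perfect complexes.

\begin{prop}[\cite{GL, NS}]\label{prop:GL}
A ring map $A\lra B$ is a homological epimorphism if and only if restriction of scalars $\D(B)\lra\D(A)$ is fully faithful. Consequently, homological epimorphisms are closed under composition and under passage to matrix rings.
\end{prop}

For a homological epimorphism we may thus regard $\D(B)$ as a full subcategory of $\D(A)$. Its inclusion has both adjoints, so it is one outer term of a recollement. The other is described by the following statement.

\begin{prop}\label{prop:kernel}
Let $f:A\lra B$ be a homological epimorphism, and let $K$ be the complex of $A$-bimodules $A\lra B$, with $A$ in degree zero.
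\begin{enumerate}
\item The kernel $\cK(f)$ is the localizing subcategory generated by $K$. It is zero if and only if $f$ is an isomorphism.
\item The kernel is smashing, and its right orthogonal is $\D(B)$.
\item The compact objects of the category $\cK(f)$ are the perfect complexes which lie in it.
\end{enumerate}
\end{prop}

\begin{proof}
For $X\in\D(A)$ there is a natural triangle
\[ X\Lotimes_AK\lra X\lra X\Lotimes_AB . \]
Since $f$ is a homological epimorphism, $K\Lotimes_AB=0$. Hence the first term lies in $\cK(f)$. The third term lies in $\D(B)$, which is right orthogonal to $\cK(f)$ by adjunction. It follows that $\D(B)$ is the whole right orthogonal, and that $-\Lotimes_AK$ is right adjoint to the inclusion of $\cK(f)$. This proves (2).

Every $X\in\cK(f)$ is isomorphic to $X\Lotimes_AK$, which is built from $K$ in the same way that $X$ is built from $A$. This proves (1). Finally, the inclusion of $\cK(f)$ preserves compact objects because its right adjoint preserves coproducts. It reflects them because it is fully faithful and itself preserves coproducts. This proves (3).
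\end{proof}

\end{document}
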